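\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\kk}{\mathbf k}
\newcommand{\bc}{\mathbf c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fX}{\mathfrak X}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\Conf}{Conf}
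\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title[Roots of congruences to prime moduli]{Roots of polynomial congruences to prime moduli over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the roots modulo primes of an irreducible separable polynomial of degree $d\geq 2$ over $\bbF_q[t]$. We prove that they are equidistributed, with a power saving, for every fixed $q$ that is large in terms of $d$. The proof is a homological sieve, with parallels in work of Das and Tosteson on spaces of curves. It also gives the low moments in the horizontal Sato--Tate conjecture for Kloosterman sums over $\bbF_q[t]$, so that for large $q$ these sums take each sign at a positive proportion of primes.
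\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an irreducible polynomial of degree $d\geq 2$ with integer coefficients. As $p$ runs over the primes and $\gamma$ over the roots of $F$ modulo $p$, how are the fractions $\gamma/p$ distributed in $\mathbb R/\mathbb Z$?

Hooley \cite{Hooley} proved that they are equidistributed if composite moduli are allowed as well, and equidistribution is conjectured to persist for prime moduli (see the appendix of \cite{KS}). For $d=2$ this is a theorem of Duke--Friedlander--Iwaniec \cite{DFI} and T\'oth \cite{Toth}, whose proofs rest on the correspondence between roots and binary quadratic forms. As far as we know, the conjecture is open for every polynomial of degree at least $3$.

Here we prove it in every degree with $\mathbb Z$ replaced by $\bbF_q[t]$, where $q$ is fixed and large in terms of $d$. There is no condition on the characteristic, so $q$ may be a prime or a power of $2$.

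Write $K=\bbF_q(t)$. A \emph{prime} is a monic irreducible polynomial in $\bbF_q[t]$. The role of the circle is played by the compact group
\[\bbT=\bbF_q((1/t))/\bbF_q[t].\]
A \emph{ball} of volume $q^{-j}$ in $\bbT$ is the set of elements with prescribed coefficients of $t^{-1},\dots,t^{-j}$. Fix a nontrivial additive character $\psi$ of $\bbF_q$, and let $e(x)$ be the value of $\psi$ on the coefficient of $t^{-1}$ in $x$. The characters of $\bbT$ are the functions $x\mapsto e(hx)$ with $h\in\bbF_q[t]$.

Let $F\in\bbF_q[t][x]$ be irreducible and separable over $K$, of degree $d\geq2$ in $x$. Let $\bbF_{q^w}$ be the constant field of $K[x]/(F)$. Then $w$ divides $d$, and $w=1$ if $F$ is absolutely irreducible. Put
\[R_n=\{(P,\gamma)\mid P\text{ prime of degree }n,\ \gamma\in\bbF_q[t]/(P),\ F(\gamma)=0\}.\]
By the prime number theorem for function fields, $\#R_n=wq^n/n+O(q^{n/2})$ when $w\mid n$. For all other large $n$ the set $R_n$ is empty.

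\begin{thm}\label{thm:roots}
Suppose that $q\geq 2^{2000dw}$. For every nonzero $h\in\bbF_q[t]$ of degree at most $n$,
\[\sum_{(P,\gamma)\in R_n}e\Big(\frac{h\gamma}{P}\Big)=O\big(q^{\,n-n/(64w)}\big),\]
and for every ball $I\subseteq\bbT$,
\[\#\{(P,\gamma)\in R_n\mid \gamma/P\in I\}=\vol(I)\,\#R_n+O\big(q^{\,n-n/(64w)}\big).\]
The implied constants depend only on $q$ and $F$. In particular, the fractions $\gamma/P$ become equidistributed in $\bbT$ as $n\to\infty$ through multiples of $w$.
\end{thm}

One can also ask about several roots at once; over $\mathbb Z$, questions of this kind have been raised by Kitaoka \cite{Kitaoka} and Hrushovski \cite{Hrushovski}. Let $L/K$ be a finite separable extension, and let $\fp$ be a prime of $L$ of residue degree one over a prime $P$. If $\alpha\in L$ is regular at $\fp$, choose $a\in\bbF_q[t]$ with $a\equiv\alpha\bmod\fp$ and set $\{\alpha\}_\fp=a/P\in\bbT$. Linear relations constrain these fractions. For instance, if $\alpha_1+\alpha_2\in\bbF_q[t]$, then $\{\alpha_1\}_\fp+\{\alpha_2\}_\fp$ tends to zero. Nonlinear relations impose no constraint.

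\begin{thm}\label{thm:joint}
Let $L/K$ be separable of degree $d$, with constant field $\bbF_{q^w}$, and suppose that $q\geq2^{2000dw}$. Let $1,\alpha_1,\dots,\alpha_s\in L$ be linearly independent over $K$. As $n\to\infty$ through multiples of $w$, the points
\[(\{\alpha_1\}_\fp,\dots,\{\alpha_s\}_\fp),\]
with $\fp$ of residue degree one over a prime of degree $n$, become equidistributed in $\bbT^s$.
\end{thm}

For example, Theorem \ref{thm:joint} applies to any $r-1$ of the roots of a degree $r$ polynomial with Galois group $S_r$, with $L$ the splitting field. (To check independence, apply to a linear relation the transpositions that involve the omitted root.)

\subsection{Kloosterman sums and the horizontal Sato--Tate conjecture}

Fix nonzero $a,b\in\bbF_q[t]$. For a prime $P\nmid ab$ of degree $n$, Weil's bound lets us write
\[\Kl(a,b;P):=\sum_{xy\equiv1\bmod P}e\Big(\frac{ax+by}{P}\Big)=2q^{n/2}\cos\theta_P,\qquad\theta_P\in[0,\pi].\]
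Over $\mathbb Z$, Katz \cite{Katz80} asked whether these angles follow the Sato--Tate measure $\mu_{ST}=\frac2\pi\sin^2\theta\,d\theta$ as the prime varies. To our knowledge, even sign changes are known there only for moduli with a bounded number of prime factors, starting with Fouvry--Michel \cite{FM}. Our method gives the following.

\begin{thm}\label{thm:kloosterman}
Let $k\geq1$ and $q\geq2^{900(k+3)}$. Then
\[\sum_{\deg P=n,\ P\nmid ab}\frac{\sin (k+1)\theta_P}{\sin\theta_P}=O\big(q^{\,n-n/64}\big),\]
with implied constant depending only on $q,a,b$.
\end{thm}

\begin{cor}\label{cor:signs}
Let $q\geq2^{4500}$. As $n\to\infty$, the sum $\Kl(a,b;P)$ is positive for a proportion at least $1/8-o(1)$ of the primes of degree $n$, and negative for a proportion at least $1/8-o(1)$. Moreover, for every interval $I\subseteq[0,\pi]$,
\[\limsup_{n\to\infty}\left|\frac{\#\{P\mid\deg P=n,\ \theta_P\in I\}}{\#\{P\mid\deg P=n\}}-\mu_{ST}(I)\right|\leq\frac{c_0}{\log q},\]
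where $c_0$ is an absolute constant.
\end{cor}

For a given $q$ we obtain only finitely many moments. So, in contrast with Theorem \ref{thm:roots}, this falls short of the full equidistribution statement.

\subsection{Proof strategy}

If $f$ is monic and squarefree of degree $n$ and $\deg a<n$, then Lagrange interpolation gives
\begin{equation}\label{eq:lagrange}
\text{coefficient of }t^{-1}\text{ in }\frac af\ =\ \text{coefficient of }t^{n-1}\text{ in }a\ =\ \sum_{f(\theta)=0}\frac{a(\theta)}{f'(\theta)}.
\end{equation}
A root of $F$ modulo $f$ is a configuration of $n$ points on the curve $F=0$ with distinct $t$-coordinates. By \eqref{eq:lagrange}, $e(h\gamma/f)$ is the trace function of a sheaf on the space of such configurations. Each point interacts with all the others through the factor $f'(\theta)$, which is why the Riemann hypothesis for curves does not apply directly. We detect prime $f$ by inclusion-exclusion over divisors. It then suffices to show that the terms of this sieve have no compactly supported cohomology in a linear range of degrees below the top, and that their Betti numbers grow at most exponentially.

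Our proof of the vanishing has a parallel in Das--Tosteson \cite{DT}. They study the complement of a discriminant in a space of sections by a homological form of inclusion-exclusion, organized by combinatorial types of divisors. The idea behind their approximation criterion \cite[Theorem 5.9]{DT} is that only types of small codimension affect homology in low degrees, and that for these types Riemann--Roch makes the conditions at different points independent.

Our sheaves are wildly ramified along the discriminant, so we cannot resolve it simplicially as they do. We work instead with the direct image of the dual sheaf on a symmetric power of the compactified curve. Artin's vanishing theorem allows us to restrict to divisors that contain a point at infinity and $2m$ prescribed triple collisions. Types of codimension at least $m$ in this locus are discarded by a dimension count. On the remaining types, interpolation shows that the collisions are independent of each other, once we fix the parameter that measures the distance to infinity. The nearby cycles for this parameter are therefore a tensor product over the collisions. At least $m$ of the factors vanish in degree $0$, so the product vanishes in degrees below $m$.

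For the Betti numbers we run inclusion-exclusion backwards. The terms of the sieve form a degenerate spectral sequence for the complement of a resultant, and this complement can be described by $O(n)$ quadratic equations.

\subsection{Summary of paper}

Section \ref{sec:review} collects the results from \'etale cohomology that we use. Section \ref{sec:sheaves} defines our sheaves on configuration spaces, together with a condition on triples of points. In Section \ref{sec:local} we factor their nearby cycles, and in Section \ref{sec:vanishing} we deduce the main geometric result, Theorem \ref{thm:vanishing}. Section \ref{sec:sieve} carries out the sieve and bounds its Betti numbers. In Section \ref{sec:proofs} we check the condition on triples in our two examples and prove the statements above.

\subsection{Relation to other work}

We know of no earlier case of Theorem \ref{thm:roots} with $d\geq3$. Quadratic congruences over $\bbF_q[t]$ enter the work of Sawin--Shusterman \cite{SS2} on prime values of quadratic polynomials, where they are handled with binary quadratic forms.

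Both of our problems have a different function field analog, in which $e(x/P)$ is replaced by $\psi(\Tr x)$, with the trace taken from $\bbF_q[t]/(P)$ to $\bbF_q$. This removes $f'(\theta)$ from \eqref{eq:lagrange} and leaves a fixed sheaf on a fixed curve, to which the theorems of Weil and Deligne apply. Chai--Li \cite{CL} answer Katz's question in that setting. That version does not concern the position of $\gamma/P$ in $\bbT$.

The case of Gauss sums, which is Patterson's conjecture, is closer to ours. There the factors $f'(\theta)$ combine into a character of the discriminant of $f$, and one can use the homology of braid groups; see Ma \cite{Ma} and the references there. Wild ramification rules out such a comparison with topology for our sheaves.

The method of \cite{DT} has been carried over to finite fields and applied to Manin's conjecture by Das--Lehmann--Tanimoto--Tosteson \cite{DLTT}; see also \cite{Tanimoto}. Our tools have other precedents as well. Cohen--Dimca--Orlik \cite{CDO} use Artin vanishing to reduce the cohomology of a local system on an arrangement complement to local conditions along one hyperplane. Li \cite{Li} uses Lefschetz theorems to move low degree homology of moduli spaces to the boundary. Sawin--Shusterman \cite{SS1,SS2} bound short character sums by means of vanishing cycles, perversity and local product decompositions. The degeneration argument in Lemma \ref{lem:betti} is Lieberman's trick from the theory of abelian schemes.

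\subsection{Further questions}

\subsubsection{Small fields}
Does Theorem \ref{thm:roots} hold for every $q$? We have not optimized the constants, and the bounds of \cite{WZ} might lower them. But any argument that multiplies an exponential Betti bound by Deligne's estimate needs $q$ to be large.

\subsubsection{All moments}
For the $k$th sum in Theorem \ref{thm:kloosterman} we use a sheaf of rank $(k+1)^n$, although its trace at a prime is at most $k+1$ in absolute value. Can this loss be avoided? That would give the full Sato--Tate law for fixed $q$.

\section{Perverse sheaves and nearby cycles}\label{sec:review}

Let $\kk$ be an algebraic closure of $\bbF_q$. Sheaves have coefficients in $\Ql\cong\mathbb C$, where $\ell\nmid q$. Varieties may be reducible. Cohomology is always taken over $\kk$, and we omit Tate twists when Frobenius plays no role.

\subsection{Perverse estimates}

We write $\pD^{\geq a}(Y)$ for the constructible complexes on $Y$ whose perverse cohomology vanishes in degrees below $a$. A lisse sheaf on a smooth variety of pure dimension $n$ lies in $\pD^{\geq n}$.

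\begin{prop}\label{prop:perverse}
Let $Y$ be a variety over $\kk$ and let $A\in\pD^{\geq a}(Y)$.
\begin{enumerate}
\item For a quasi-finite morphism $f$, the functors $Rf_*$ and $f^!$ preserve $\pD^{\geq a}$.
\item The restriction of $A$ to a Cartier divisor lies in $\pD^{\geq a-1}$.
\item If $Y$ is proper over an affine variety, with fibers of dimension at most $b$, then $H^i_c(Y,A)=0$ for $i<a-b$.
\item We have $H^i(Y,A)=0$ for $i<a-\dim Y$.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (4) are cases of \cite[4.2.4]{BBD}, and (2) is \cite[4.1.10]{BBD}. Part (3) combines \cite[4.2.4]{BBD} with Artin's theorem \cite[4.1.2]{BBD}.
\end{proof}

\subsection{Milnor fibers}

Let $T$ be the strict henselization of $\bbA^1$ at $0$, let $\eta$ be its generic point, and let $\bar\eta$ be an algebraic closure of $\eta$. Suppose we are given a morphism of varieties $\lambda:Y\to\bbA^1$, an open subset $j:Y^\circ\to Y$ on which $\lambda$ is invertible, a lisse sheaf $\cL$ on $Y^\circ$, and a closed point $y$ with $\lambda(y)=0$. The \emph{Milnor fiber} at $y$ is
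\[(Y_{(y)}\times_YY^\circ)\times_\eta\bar\eta,\]
where $Y_{(y)}$ is the strict henselization. Let $\Psi_y(\cL)$ be its cohomology complex with coefficients in $\cL$. This is the stalk at $y$ of the nearby cycles of $(Rj_*\cL)|_{Y_\eta}$. It vanishes in negative degrees, and $H^0\Psi_y(\cL)$ is the space of sections of $\cL$ on the Milnor fiber.

\begin{prop}\label{prop:nearby}
With this notation, the following hold.
\begin{enumerate}
\item If $\Psi_y(\cL)$ vanishes in degrees below $m$, then so does $(Rj_*\cL)_y$.
\item If $\Phi:Y'\to Y$ is smooth at $y'$ and $\Phi(y')=y$, then $\Psi_{y'}(\Phi^*\cL)\cong\Psi_y(\cL)$, where $\lambda$ and $Y^\circ$ are pulled back to $Y'$.
\item Given finitely many such data $(Y_a,\lambda,Y_a^\circ,\cL_a,y_a)$, on their fiber product over $\bbA^1$ we have $\Psi_{(y_a)}(\boxtimes_a\cL_a)\cong\bigotimes_a\Psi_{y_a}(\cL_a)$.
\end{enumerate}
\end{prop}
\begin{proof}
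Part (1) follows from the Hochschild--Serre spectral sequence for $\bar\eta/\eta$, and (2) is smooth base change. For (3), direct images commute with external products over the field $\eta$ by \cite[4.2.7]{BBD}, and nearby cycles commute with external products by Gabber's theorem \cite[Th\'eor\`eme 4.7]{Illusie}.
\end{proof}

\subsection{Weights and Betti numbers}

Put $b_c(Y,\cL)=\sum_i\dim H^i_c(Y,\cL)$. Suppose that $Y$ and $\cL$ are defined over $\bbF_q$, that $\cL$ is lisse and pure of weight $0$, and that $H^i_c(Y,\cL)=0$ for $i>i_0$. The Grothendieck trace formula and Deligne's theorem \cite[3.3.1]{Deligne} give
\begin{equation}\label{eq:deligne}
\Big|\sum_{y\in Y(\bbF_q)}\tr(\mathrm{Frob}_y\mid\cL)\Big|\leq b_c(Y,\cL)\,q^{i_0/2}.
\end{equation}
We write $\cL_\psi(\varphi)$ for the Artin--Schreier sheaf of a function $\varphi$.

\begin{thm}[Katz {\cite[Theorem 12]{Katz01}}]\label{thm:katz}
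Let $Y\subseteq\bbA^N_{\bbF_q}$ be defined by $N'$ equations of degree at most $\delta$, and let $\varphi$ be a polynomial of degree at most $\delta$. Then $b_c(Y,\cL_\psi(\varphi))\leq3(\delta+2)^{N+N'}$.
\end{thm}

\section{Sheaves on configuration spaces}\label{sec:sheaves}

This section sets up a class of sheaves that covers both applications, which we follow as running examples.

\subsection{The construction}

Fix the following data over $\kk$:
\begin{itemize}
\item a smooth projective curve $C$, possibly disconnected, and a finite map $t:C\to\bbP^1$;
\item a nonempty open set $U\subseteq\bbA^1$ over which $t$ is \'etale, with preimage $C^\circ$;
\item a lisse sheaf $\cG$ on $C^\circ\times\Gm$ that is tamely ramified along $z=0$, where $z$ is the coordinate on $\Gm$.
\end{itemize}
Nothing is assumed at $z=\infty$ or along $C-C^\circ$.

\begin{defn}
Let $X_n\subseteq(C^\circ)^n$ be the open set of tuples $(c_1,\dots,c_n)$ for which the values $t_i=t(c_i)$ are distinct. On $X_n$ define
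\[z_i=\prod_{j\neq i}(t_i-t_j)^{-1},\qquad\cG_n=\bigotimes_{i=1}^n(c_i,z_i)^*\cG.\]
The group $S_n$ acts freely on $X_n$, and it acts on $\cG_n$ by permuting the factors. We write $\cF_n$ for the resulting lisse sheaf on $\Conf_n=X_n/S_n$.
\end{defn}

Note that $z_i=1/f'(t_i)$, where $f=\prod_j(t-t_j)$.

Suppose now that the data are defined over $\bbF_q$. Let $\cP_n$ be the set of closed points $\fp$ of $C^\circ$ of degree $n$ whose image $P$ in $U$ also has degree $n$. These are exactly the points of $\Conf_n(\bbF_q)$ at which Frobenius acts on the configuration as an $n$-cycle. At such a point Frobenius permutes the tensor factors of $\cF_n$ cyclically. Its trace is therefore
\begin{equation}\label{eq:trace}
\tau(\fp)=\tr\big(\mathrm{Frob}_{q^n}\mid\cG_{(c,\,1/P'(t(c)))}\big),
\end{equation}
where $c\in C^\circ(\bbF_{q^n})$ is any point above $\fp$.

\begin{ex}\label{ex:roots}
Let $L=K(\xi)$, where $\xi$ is a root of an irreducible separable polynomial $F=\sum_{j=0}^da_jx^j\in\bbF_q[t][x]$. Let
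\[\alpha=(b_0+b_1\xi+\dots+b_{d-1}\xi^{d-1})/b,\qquad b,b_j\in\bbF_q[t],\quad b\neq0.\]
Put $\Delta=b\,a_d\operatorname{disc}(F)$ and $U=\{\Delta\neq0\}$. Let $C$ be the smooth projective curve over $\bbF_q$ with function field $L$, so that $C^\circ=\Spec\bbF_q[t,\Delta^{-1}][x]/(F)$. Take $\cG=\cL_\psi(\alpha z)$. It is pure of weight $0$ and unramified along $z=0$. By \eqref{eq:lagrange} and \eqref{eq:trace},
\[\tau(\fp)=e(\{\alpha\}_\fp).\]
\end{ex}

\begin{ex}\label{ex:kloosterman}
The direct image with compact supports of $\cL_\psi(x+y/x)$ along the projection $y:\Gm^2\to\Gm$ is $\cK[-1]$, where $\cK$ is the Kloosterman sheaf. This sheaf is lisse of rank $2$ and pure of weight $1$, with determinant $\Ql(-1)$. Its monodromy at $0$ is tame, unipotent and nontrivial, and its geometric monodromy group is $\SL_2$; see \cite[4.1.1, 7.4.3, 11.1]{Katz88}.

Take $C=\bbP^1$ and $U=\{ab\neq0\}$. Let $\cG$ be the pullback of $\Sym^k(\cK(1/2))$ along $(t,z)\mapsto a(t)b(t)z^2$. It is pure of weight $0$ and tame along $z=0$. If $\theta$ is a root of $P$, then \eqref{eq:lagrange} and a rescaling of $x$ give
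\[\Kl(a,b;P)=\sum_{x\in\bbF_{q^n}^\times}\psi\Big(\Tr\Big(x+\frac{a(\theta)b(\theta)}{P'(\theta)^2\,x}\Big)\Big).\]
Hence $\tau(P)=(-1)^k\sin((k+1)\theta_P)/\sin\theta_P$.
\end{ex}

\subsection{Cancelling triples}

Let $\Sigma\subseteq\bbA^3$ be the space of triples $(\sigma_1,\sigma_2,\sigma_3)$ of distinct points, and put $\zeta_i=\prod_{j\neq i}(\sigma_i-\sigma_j)^{-1}$. We have
\begin{equation}\label{eq:plane}
\zeta_1+\zeta_2+\zeta_3=0.
\end{equation}
For $y\in C^\circ(\kk)$, let $\cG_y$ be the restriction of $\cG$ to $\{y\}\times\Gm$.

\begin{defn}
Let $y_1,y_2,y_3\in C^\circ(\kk)$ be points in the same fiber of $t$, not necessarily distinct. The triple $(y_1,y_2,y_3)$ is \emph{cancelling} if the dual of the sheaf
\begin{equation}\label{eq:triple}
\zeta_1^*\cG_{y_1}\otimes\zeta_2^*\cG_{y_2}\otimes\zeta_3^*\cG_{y_3}
\end{equation}
has no nonzero global section on $\Sigma$.
\end{defn}

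The condition does not depend on the order of the three points.

\begin{remark}
In Example \ref{ex:roots}, suppose that $\alpha\in K$. Then $\alpha$ is constant on fibers, and \eqref{eq:plane} shows that no triple is cancelling. This reflects the failure of Theorem \ref{thm:roots} for $d=1$.
\end{remark}

\section{Local models at infinity}\label{sec:local}

In this section we study the direct image of the dual sheaf $\cG_n^\vee$ along the open immersion $j:X_n\to C^n$.

\begin{defn}
Let $\bc=(c_1,\dots,c_n)\in C^n(\kk)$. A \emph{cluster} of $\bc$ is a maximal set of indices on which $t(c_i)$ is constant. A cluster is \emph{cancelling} if it has exactly three elements and the corresponding points form a cancelling triple. An index $i$ is \emph{simple} if $\{i\}$ is a cluster and $c_i\in C^\circ$. We call $\bc$ \emph{unobstructed} if more than $n/2$ indices are simple.
\end{defn}

\begin{prop}\label{prop:local}
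Let $\bc$ be unobstructed, with at least $m$ cancelling clusters, and suppose that $t(c_i)=\infty$ for some $i$. Then the stalk of $Rj_*\cG_n^\vee$ at $\bc$ vanishes in degrees below $m$.
\end{prop}

We fix such a point $\bc$ for the rest of the section. Let $I_1,\dots,I_m$ be distinct cancelling clusters, let $J$ be the set of simple indices, and let $I_0$ consist of all remaining indices.

\subsection{Separating the clusters}

Choose $x\in\kk$ different from all the values of $t$ at $\bc$. Put $C'=C-t^{-1}(x)$ and $s=1/(t-x)$. On $(C')^n$ consider the regular functions
\[s_i=s(c_i),\qquad\lambda=s_1\cdots s_n.\]
The function $\lambda$ vanishes at $\bc$ and is invertible on $X_n\cap(C')^n$. Since $t_i-t_j=(s_j-s_i)/(s_is_j)$, we have
\begin{equation}\label{eq:z}
z_i=\frac{\lambda\,s_i^{\,n-2}}{\prod_{j\neq i}(s_j-s_i)}.
\end{equation}
Let $W\subseteq(C')^n$ be the open neighborhood of $\bc$ on which $c_i\in C^\circ$ for $i\notin I_0$, and on which $s_i\neq s_j$ whenever $i$ and $j$ lie in different clusters of $\bc$.

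For a set $I$ of indices, put $g_I(S)=\prod_{i\in I}(s_i-S)$. Define polynomials in $S$ by
\[Q_0=S\,g_{I_0},\qquad Q_a=g_{I_a}\quad(1\leq a\leq m).\]
For $0\leq a\leq m$, let $u_a$ be the remainder of $\prod_{i\notin I_a}(s_i-S)$ on division by $Q_a$. Its coefficients are regular functions on $W$. Evaluating at the roots of $Q_a$ gives
\begin{equation}\label{eq:model}
\lambda=u_0(0)\prod_{i\in I_0}s_i,\qquad
z_i=\frac{\lambda\,s_i^{\,n-2}}{u_a(s_i)\prod_{j\in I_a-\{i\}}(s_j-s_i)}\quad(i\in I_a).
\end{equation}
Thus the points indexed by $I_a$ see the other points only through $u_a$ and $\lambda$.

Let $\Poly_r$ be the affine space of polynomials of degree less than $r$. We define the \emph{local models}
\[M_0=(C')^{I_0}\times\Poly_{|I_0|+1},\qquad M_a=\bbA^1\times(C')^{I_a}\times\Poly_3\quad(1\leq a\leq m),\]
and write $u_a$ for the last coordinate. Each has a map $\lambda$ to $\bbA^1$, given on $M_0$ by the first formula in \eqref{eq:model} and on the other $M_a$ by the first projection.

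Let $M_a^\circ\subseteq M_a$ be the open set where $\lambda\neq0$, the points $c_i$ lie in $C^\circ$, the $s_i$ are distinct, and all $u_a(s_i)$ are nonzero. The second formula in \eqref{eq:model} defines invertible functions $z_i$ on $M_a^\circ$. We obtain a lisse sheaf
\[\cL_a=\bigotimes_{i\in I_a}(c_i,z_i)^*\cG^\vee\quad\text{on }M_a^\circ.\]
By \eqref{eq:model}, the functions $\lambda$, $c_i$, $u_a$ on $W$ define a morphism over $\bbA^1$,
\[\Phi=(\Phi_0,\dots,\Phi_m):W\longrightarrow M:=M_0\times_{\bbA^1}\dots\times_{\bbA^1}M_m.\]
The preimage of the fiber product of the $M_a^\circ$ is $X_n\cap W$, and on this set
\begin{equation}\label{eq:factor}
\cG_n^\vee=\Phi^*(\cL_0\boxtimes\dots\boxtimes\cL_m)\otimes\bigotimes_{i\in J}(c_i,z_i)^*\cG^\vee.
\end{equation}

\begin{lem}\label{lem:smooth}
The morphism $\Phi$ is smooth at $\bc$.
\end{lem}
\begin{proof}
Let $I=I_0\cup\dots\cup I_m$. We have $M=(C')^I\times\prod_a\Poly_{\deg Q_a}$. Both $W$ and $M$ are smooth over $(C')^I$, so we may fix the points $c_i$ with $i\in I$ at their values in $\bc$. The map then factors as
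\[(c_i)_{i\in J}\longmapsto g_J\longmapsto(u_0,\dots,u_m).\]
The first arrow takes values in the affine space of polynomials of degree $|J|$ with leading coefficient $(-1)^{|J|}$. It is \'etale at $\bc$, because the indices in $J$ are simple.

The second arrow is affine-linear, and we claim that it is surjective. The polynomials $Q_0,\dots,Q_m$ are pairwise coprime, since each $I_a$ is a union of clusters and $s$ does not vanish on $C^\circ\cap C'$. The sum of their degrees is $n-|J|+1$, which is at most $|J|$ because $\bc$ is unobstructed. By the Chinese remainder theorem, the residues of $g_J$ modulo the $Q_a$ can be prescribed arbitrarily. Finally, $u_a$ is the residue of $g_J$ times $\prod_{b\neq a}g_{I_b}$, and this product is invertible modulo $Q_a$.
\end{proof}

\subsection{The contribution of a triple}

\begin{lem}\label{lem:triple}
For $1\leq a\leq m$ we have $H^0\Psi_{\Phi_a(\bc)}(\cL_a)=0$.
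\end{lem}
\begin{proof}
Write $I_a=\{1,2,3\}$ and $\Phi_a(\bc)=(0,y_1,y_2,y_3,u)$. Let $s_*$ be the common value of $s(y_i)$. Both $s_*$ and $u(s_*)$ are nonzero.

The Milnor fiber is connected. Indeed, $M_a$ is smooth over $\bbA^1$, so its strict henselization remains a regular local scheme after base change to the normalization of $T$ in any finite extension of $\eta$. The Milnor fiber is thus a nonempty open subset of a limit of integral schemes. A nonzero section of $\cL_a$ on it is therefore nonzero in every stalk. So it suffices to find a nonempty scheme over the Milnor fiber on which $\cL_a$ has no nonzero section.

Let $R$ be the coordinate ring of $\Sigma$. Since $s$ is \'etale at each $y_i$, there is a morphism $\Spec R[[\epsilon]]\to M_a$, constant equal to $\Phi_a(\bc)$ modulo $\epsilon$, with
\[\lambda=u(s_*)\,s_*^{\,2-n}\,\epsilon^2,\qquad s_i=s_*-\epsilon\sigma_i,\qquad u_a=u.\]
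It factors through the completion at $\Phi_a(\bc)$, hence through the strict henselization. It maps the locus $\epsilon\neq0$ into $M_a^\circ$. Let $\Omega$ be an algebraic closure of $\kk((\epsilon))$. After lifting $\Spec\Omega\to\eta$ to $\bar\eta$, we get a morphism to the Milnor fiber from
\[Y=\Spec\big(R[[\epsilon]]\otimes_{\kk[[\epsilon]]}\Omega\big).\]

The factors $\epsilon^2$ cancel in \eqref{eq:model}. Hence $z_i$ is a unit of $R[[\epsilon]]$, congruent to $\zeta_i$ modulo $\epsilon$. It follows that the pullback of $\cL_a$ extends to a lisse sheaf on $\Spec R[[\epsilon]]$, whose restriction to $\epsilon=0$ is the dual of \eqref{eq:triple}. Since the triple is cancelling, this extension has no nonzero invariants under $\pi_1(\Spec R[[\epsilon]])=\pi_1(\Sigma)$.

It remains to see that $Y$ is connected and that $\pi_1(Y)$ surjects onto this group. A connected finite \'etale cover of $\Spec R[[\epsilon]]$ has the form $\Spec R'[[\epsilon]]$, where $\Spec R'$ is a connected finite \'etale cover of $\Sigma$. In particular $R'$ is a domain. Any finite extension of $\kk((\epsilon))$ has ring of integers of the form $\kk[[\epsilon']]$, and
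\[R'[[\epsilon]]\otimes_{\kk[[\epsilon]]}\kk[[\epsilon']]=R'[[\epsilon']]\]
is again a domain. Passing to the limit and inverting $\epsilon$, we find that the cover remains connected over $Y$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We take Milnor fibers for $\lambda:W\to\bbA^1$ and the open set $X_n\cap W$. Let $i\in J$. By \eqref{eq:z}, $z_i$ is $\lambda$ times a unit on $W$. Hence $(c_i,z_i)$ maps $W_{(\bc)}$ to the strict henselization of $C^\circ\times\bbA^1$ at a point of $z=0$. By tameness and Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the monodromy of $\cG$ there becomes trivial once we adjoin all roots of $z$ of order prime to $q$. On the Milnor fiber, $\lambda$ and the units of $W_{(\bc)}$ have all such roots. So $(c_i,z_i)^*\cG^\vee$ is constant on the Milnor fiber.

By \eqref{eq:factor}, Lemma \ref{lem:smooth}, and parts (2) and (3) of Proposition \ref{prop:nearby}, the complex $\Psi_\bc(\cG_n^\vee)$ is now a direct sum of copies of
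\[\bigotimes_{a=0}^m\Psi_{\Phi_a(\bc)}(\cL_a).\]
The factor with $a=0$ vanishes in negative degrees. By Lemma \ref{lem:triple}, each of the other $m$ factors vanishes in degrees below $1$. So the product vanishes in degrees below $m$, and Proposition \ref{prop:nearby}(1) completes the proof.
\end{proof}

\section{Stratifying symmetric powers}\label{sec:vanishing}

We now pass from stalks to global cohomology. Let $C_1,\dots,C_w$ be the connected components of $C$. Up to reordering the coordinates, each connected component of $X_n$ is a dense open subset of a product $\prod_bC_b^{n_b}$ with $\sum_bn_b=n$. We call $(n_1,\dots,n_w)$ its \emph{multidegree}.

\begin{thm}\label{thm:vanishing}
Suppose that infinitely many fibers of $t$ contain a cancelling triple. Let $m\geq0$ be an integer, and let $X$ be a component of $X_n$ whose multidegree satisfies $n_b\geq16m$ for all $b$. Then
\[H^i_c(X,\cG_n)=0\qquad\text{for }i>2n-m.\]
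\end{thm}

\begin{proof}
We may assume $m\geq1$. Put $Z_0=\prod_b\Sym^{n_b}C_b$, and let $\pi:\prod_bC_b^{n_b}\to Z_0$ be the quotient map. Define
\[A=\pi_*Rj_*(\cG_n^\vee|_X).\]
Then $A\in\pD^{\geq n}(Z_0)$ by Proposition \ref{prop:perverse}(1). By Poincar\'e duality on $X$, it suffices to prove that $H^i(Z_0,A)=0$ for $i<m$. We do this in three steps.

\smallskip
(1) \emph{Imposing collisions.} Choose cancelling triples above $2m$ distinct points $x_1,\dots,x_{2m}\in U$, and choose a point of $C$ above $\infty$. Let $E$ be the divisor of degree $6m+1$ formed by all these points, counted with multiplicity. Choose a chain $0=E_0<E_1<\dots<E_{6m+1}=E$ that adds one point at a time, and put
\[Z_r=\{D\in Z_0\mid D\geq E_r\}.\]
Subtracting $E_r$ identifies $Z_r$ with a product of symmetric powers. So $Z_r$ is smooth of dimension $n-r$, and $Z_{r+1}$ is a Cartier divisor in it. Proposition \ref{prop:perverse}(2) gives $A|_{Z_r}\in\pD^{\geq n-r}$.

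Suppose that $E_{r+1}=E_r+y$ with $y\in C_b$, and put $\nu=n_b-\deg(E_r|_{C_b})$. Then $\nu\geq16m-6m\geq m$. The difference $Z_r-Z_{r+1}$ is the product of the affine variety $\Sym^\nu(C_b-y)$ with a projective variety of dimension $n-r-\nu$. By Proposition \ref{prop:perverse}(3),
\[H^i_c(Z_r-Z_{r+1},A)=0\qquad\text{for }i<\nu.\]
Hence $H^i(Z_r,A)\to H^i(Z_{r+1},A)$ is injective for $i<m$. Writing $Z=Z_{6m+1}$, we are reduced to showing that $H^i(Z,A)=0$ for $i<m$.

\smallskip
(2) \emph{Discarding types of large codimension.} Put $n'=n-6m-1=\dim Z$ and $U'=U-\{x_1,\dots,x_{2m}\}$. For $D=E+D'\in Z$, define
\[\kappa(D)=n'-\#\big(t(\operatorname{supp}D')\cap U'\big).\]
This function is upper semicontinuous. Since $t$ is finite and $\bbP^1-U'$ is a finite set, the locus where $\kappa=r$ has dimension at most $n'-r$. So $B=\{\kappa\geq m\}$ is closed, of dimension at most $n'-m$.

Let $\iota:B\to Z$ be the inclusion. As $A|_Z\in\pD^{\geq n'}$, parts (1) and (4) of Proposition \ref{prop:perverse} give
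\[H^i_B(Z,A|_Z)=H^i(B,\iota^!(A|_Z))=0\qquad\text{for }i<m.\]
Thus $H^i(Z,A)\to H^i(Z-B,A)$ is injective for $i<m$.

\smallskip
(3) \emph{The remaining types are unobstructed.} Let $D=E+D'$ be a closed point of $Z-B$. Let $p_0$ be the degree of the part of $D'$ that does not lie above $U'$. Let $p_1,p_2,\dots$ be the multiplicities greater than $1$ of the divisor $t_*D'$ at points of $U'$. Then
\[p_0+\sum_{r\geq1}(p_r-1)=\kappa(D)\leq m-1.\]
Let $\bc\in\pi^{-1}(D)$. The number of its indices that are not simple is at most
\[\deg E+p_0+\sum_{r\geq1}p_r\leq(6m+1)+2(m-1)<8m\leq n/2.\]
So $\bc$ is unobstructed. At most $p_0<m$ of the points $x_1,\dots,x_{2m}$ lie in $t(\operatorname{supp}D')$, so $\bc$ has at least $m$ cancelling clusters. One of its coordinates lies above $\infty$. Proposition \ref{prop:local} therefore applies to every $\bc\in\pi^{-1}(D)$, and the stalk $A_D$ vanishes in degrees below $m$.

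Hence the cohomology sheaves of $A$ vanish on $Z-B$ in degrees below $m$, and $H^i(Z-B,A)=0$ for $i<m$.
\end{proof}

\section{The sieve}\label{sec:sieve}

\subsection{Inclusion-exclusion}

Let $V$ be the rank $n$ local system on $\Conf_n$ attached to the permutation representation of $S_n$. If $g\in S_n$ has cycles of lengths $l_1,l_2,\dots$, then
\[\sum_{r=0}^n(-u)^r\tr(g\mid\Lambda^rV)=\prod_i(1-u^{l_i}).\]
Differentiating at $u=1$ gives
\begin{equation}\label{eq:sieve}
\sum_{r=1}^n(-1)^{r-1}\frac rn\tr(g\mid\Lambda^rV)=\begin{cases}1&\text{if $g$ is an $n$-cycle,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{remark}
The stalk of $\Lambda^rV$ at a configuration has one line for each subdivisor of degree $r$, on which permutations of that subdivisor act by the sign. These lines are the homology groups of intervals in the poset of subdivisors. So $\Lambda^rV$ plays the part of the M\"obius complexes in the bar construction of \cite[\S5.1]{DT}, and \eqref{eq:sieve} is the usual formula for the von Mangoldt function as a sum over divisors.
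\end{remark}

\begin{prop}\label{prop:sieve}
Suppose that $C,t,U,\cG$ are defined over $\bbF_q$, that $C$ is connected over $\bbF_q$ with constant field $\bbF_{q^w}$, and that $\cG$ is pure of weight $0$. Suppose also that infinitely many geometric fibers of $t$ contain a cancelling triple. Then
\[\Big|\sum_{\fp\in\cP_n}\tau(\fp)\Big|\leq q^{1/2}B_n\,q^{\,n-n/(32w)},\qquad B_n:=\sum_{r=0}^nb_c(\Conf_n,\cF_n\otimes\Lambda^rV).\]
\end{prop}
\begin{proof}
Frobenius permutes the $w$ geometric components of $C$ cyclically. So every point of $\Conf_n(\bbF_q)$ has multidegree $(n/w,\dots,n/w)$, and we may assume $w\mid n$. The configurations of this multidegree form an open and closed subvariety $Y\subseteq\Conf_n$, defined over $\bbF_q$. Let $\tilde Y$ be its preimage in $X_n$. We have
\[H^i_c(Y,\cF_n\otimes\Lambda^rV)=\big(H^i_c(\tilde Y,\cG_n)\otimes\Lambda^r(\Ql^{\,n})\big)^{S_n}.\]
By Theorem \ref{thm:vanishing}, this vanishes for $i>2n-m$, where $m=\lfloor n/(16w)\rfloor$. Multiply \eqref{eq:sieve} by the trace function of $\cF_n$, sum over $Y(\bbF_q)$, and apply \eqref{eq:deligne} for each $r$. The result is at most $B_nq^{n-m/2}$ in absolute value.
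\end{proof}

\subsection{Betti numbers}

Let $\fX$ be a system of $\rho'$ polynomial equations of degree at most $2$ in unknowns $x_0,\dots,x_{\rho-1}$, with coefficients in $\bbF_q[t]$. Let $\Delta\in\bbF_q[t]$ be nonzero. We write $\fX_n$ for the variety over $\bbF_q$ that parameterizes:
\begin{itemize}
\item a monic polynomial $f$ of degree $n$, coprime to $\Delta f'$;
\item polynomials $x_0,\dots,x_{\rho-1}$ of degree less than $n$ that solve $\fX$ modulo $f$.
\end{itemize}
Let $\varphi:\fX_n\to\bbA^1$ be the coefficient of $t^{n-1}$ in $x_0$. As before, let $V$ be the permutation local system on the roots of $f$.

\begin{lem}\label{lem:betti}
If $\Delta$ and the coefficients of $\fX$ have degree at most $n$, then
\[\sum_{r=0}^nb_c(\fX_n,\cL_\psi(\varphi)\otimes\Lambda^rV)\leq3\cdot4^{(\rho+5\rho'+14)n}.\]
\end{lem}
\begin{proof}
Let $\varpi:G\to\fX_n$ be the torus of units $v$ modulo $f$. It becomes $\Gm^n$ once the roots of $f$ are ordered. The compactly supported cohomology of $\Gm$ has rank one in degrees $1$ and $2$. The K\"unneth formula, with its sign rule, therefore gives $R^{2n-r}\varpi_!\Ql\cong\Lambda^rV$. The Leray spectral sequence takes the form
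\[E_2^{i,2n-r}=H^i_c(\fX_n,\cL_\psi(\varphi)\otimes\Lambda^rV)\ \Longrightarrow\ H^{i+2n-r}_c(G,\cL_\psi(\varphi)).\]
The squaring map is a finite endomorphism of $G$ over $\fX_n$. It acts by $1$ on $H^1_c(\Gm)$ and by $2$ on $H^2_c(\Gm)$, hence by $2^{n-r}$ on row $2n-r$. These scalars are distinct, so all differentials vanish. The sum in the statement is thus $b_c(G,\cL_\psi(\varphi))$.

We can describe $G$ by the polynomial $f$ and $\rho+3$ polynomials $x_0,\dots,x_{\rho-1},v,v_1,v_2$ of degree less than $n$. They are subject to $\rho'+2$ congruences modulo $f$, namely those of $\fX$ together with
\[vv_1\equiv1,\qquad\Delta f'v_2\equiv1.\]
Each congruence has the form $Q\equiv0$ with $\deg_tQ<3n$. Replace it by the equation $Q=gf$, where $g$ is a new polynomial of degree less than $2n$. This adds $2n$ variables and $3n$ equations of degree at most $2$. The polynomials $v_1$, $v_2$ and $g$ are uniquely determined by the other data, so we obtain a closed embedding of $G$ in affine space. The number of variables plus the number of equations is
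\[n+(\rho+3)n+5(\rho'+2)n=(\rho+5\rho'+14)n.\]
Since $\varphi$ is linear, Theorem \ref{thm:katz} with $\delta=2$ gives the bound.
\end{proof}

\section{Finding cancelling triples}\label{sec:proofs}

To apply Proposition \ref{prop:sieve}, we must exhibit cancelling triples and write our sheaves in the form required by Lemma \ref{lem:betti}. We treat roots of congruences in \S\ref{sub:roots} and \S\ref{sub:main}, and Kloosterman sums in \S\ref{sub:kloosterman}.

\subsection{Weyl sums}\label{sub:roots}

We use the notation of Example \ref{ex:roots}, and let $\bbF_{q^w}$ be the constant field of $L$.

\begin{lem}\label{lem:rootstriple}
If $\alpha\notin K$, then infinitely many fibers of $t$ contain a cancelling triple.
\end{lem}
\begin{proof}
The algebra $L\otimes_KL$ is reduced because $L/K$ is separable, and $\alpha\otimes1\neq1\otimes\alpha$ in it. So the open set of $(y_1,y_2)\in C^\circ\times_UC^\circ$ with $\alpha(y_1)\neq\alpha(y_2)$ is nonempty. It is \'etale over $U$, so it meets infinitely many fibers.

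For such a pair, consider the triple $(y_1,y_2,y_2)$. By \eqref{eq:plane}, the sheaf \eqref{eq:triple} is $\cL_\psi((\alpha(y_1)-\alpha(y_2))\zeta_1)$. The function $\zeta_1$ has a simple pole along $\sigma_1=\sigma_2$, so this rank one sheaf is ramified there. Hence its dual has no nonzero section.
\end{proof}

\begin{prop}\label{prop:weyl}
Suppose that $\alpha\notin K$, that $\deg\Delta<n$, and that all $a_j$ and $b_j$ have degree at most $n$. Then
\[\Big|\sum_{\fp\in\cP_n}e(\{\alpha\}_\fp)\Big|\leq3q^{1/2}\,2^{26dn}\,q^{\,n-n/(32w)}.\]
If $q\geq2^{2000dw}$, the right side is at most $3q^{1/2}q^{\,n-n/(64w)}$.
\end{prop}
\begin{proof}
Note that $d\geq2$. Let $\fX$ be the following system of $d$ equations in $x_0,\dots,x_{d-1}$:
\begin{gather*}
x_1x_j=x_{j+1}\quad(1\leq j\leq d-2),\\
a_dx_1x_{d-1}+\sum_{j=1}^{d-1}a_jx_j+a_0=0,\qquad bx_0=b_0+\sum_{j=1}^{d-1}b_jx_j.
\end{gather*}
Over $U$ it defines $C^\circ$, with $x_0=\alpha$ and $x_j=\xi^j$ for $j\geq1$. After we order the roots of $f$, a solution modulo $f$ is the same as a point of $C^\circ$ above each root. Hence $\fX_n\cong\Conf_n$. By \eqref{eq:lagrange}, $\varphi$ pulls back to $\sum_i\alpha(c_i)z_i$ on $X_n$, so $\cL_\psi(\varphi)\cong\cF_n$. Lemma \ref{lem:betti} with $\rho=\rho'=d$ gives
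\[B_n\leq3\cdot4^{(6d+14)n}\leq3\cdot2^{26dn}.\]
The first claim now follows from Proposition \ref{prop:sieve} and Lemma \ref{lem:rootstriple}. The second holds because $26\cdot64\leq2000$.
\end{proof}

\subsection{Proof of the equidistribution theorems}\label{sub:main}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Put $\Delta=a_d\operatorname{disc}(F)$. We may assume that $n$ exceeds the degrees of $\Delta$ and of all $a_j$, since smaller $n$ are absorbed by the implied constant. Then $R_n$ is in bijection with $\cP_n$, and $\gamma/P=\{\xi\}_\fp$. Proposition \ref{prop:weyl} with $\alpha=h\xi$ and $b=1$ gives the first estimate.

A ball $I$ of volume $q^{-j}$ containing a point $x_*$ has indicator function
\[x\longmapsto q^{-j}\sum_{\deg h<j}e(h(x-x_*)).\]
If $j\leq n$, the term $h=0$ gives the main term, and the first estimate bounds the others. If $j>n$, then $I$ lies in a ball of volume $q^{-n}$. In that case the count and the main term are both $O(q^{n-n/(64w)})$.
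\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
A nontrivial character of $\bbT^s$ is given by a nonzero tuple $(h_1,\dots,h_s)$ of polynomials. Its value at our point is $e(\{\alpha\}_\fp)$, where $\alpha=\sum_jh_j\alpha_j$. By linear independence, $\alpha\notin K$. Choose a primitive element $\xi$ of $L/K$ and write $\alpha$ as in Example \ref{ex:roots}. For large $n$, the primes in the statement are exactly those in $\cP_n$, and Proposition \ref{prop:weyl} applies. Since $\#\cP_n\sim wq^n/n$ for $w\mid n$, the average of the character tends to zero. Weyl's criterion completes the proof.
\end{proof}

\subsection{Kloosterman sums}\label{sub:kloosterman}

We now use the notation of Example \ref{ex:kloosterman}.

\begin{lem}\label{lem:kltriple}
For $k\geq1$ and every $x\in U(\kk)$, the triple $(x,x,x)$ is cancelling.
\end{lem}
\begin{proof}
Let $\Pi\subseteq\Gm^3$ be the surface $z_1+z_2+z_3=0$. Let $\cK_i$ be the pullback of $\cK$ to $\Pi$ along $a(x)b(x)z_i^2$, and let $\Gamma\subseteq\SL_2^3$ be the geometric monodromy group of $\cK_1\oplus\cK_2\oplus\cK_3$. A dominant map of smooth connected varieties induces a map of fundamental groups whose image has finite index. As $\SL_2$ is connected, $\Gamma$ surjects onto the first factor.

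Consider the divisor $z_1=0$ in the plane containing $\Pi$. At its generic point $z_2$ and $z_3$ are units. So its inertia group acts trivially on $\cK_2$ and $\cK_3$, while it acts on $\cK_1$ through a nontrivial unipotent group. Thus $\Gamma\cap(\SL_2\times1\times1)$ is a normal subgroup of $\SL_2$ containing a nontrivial unipotent element, and it must be all of $\SL_2$.

The map $(\zeta_1,\zeta_2,\zeta_3):\Sigma\to\Pi$ is dominant, since $\zeta_1/\zeta_2$ is nonconstant and the $\zeta_i$ are homogeneous of degree $-2$. So the monodromy group on $\Sigma$ still contains $\SL_2\times1\times1$. Under this subgroup, the dual of \eqref{eq:triple} is a sum of copies of the nontrivial irreducible representation $\Sym^k$. It therefore has no nonzero invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kloosterman}]
Put $\Delta=ab$. We may assume $n>\deg\Delta$. Let $\fX$ be the system
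\[x_jy_j=1\quad(1\leq j\leq k),\qquad x_0=\sum_{j=1}^k(ax_j+by_j),\]
which has $\rho=2k+1$ unknowns and $\rho'=k+1$ equations. Forgetting the solution gives a map $\fX_n\to\Conf_n$. Its base change to $X_n$ is the projection from $X_n\times\Gm^{kn}$, and by \eqref{eq:lagrange} the function $\varphi$ becomes
\[\sum_{i=1}^n\sum_{j=1}^kz_i\big(a(t_i)x_{ij}+b(t_i)x_{ij}^{-1}\big).\]

Let $\cF_n'$ be the sheaf on $\Conf_n$ constructed like $\cF_n$, but from $\cK^{\otimes k}$ in place of $\Sym^k\cK$. Geometrically, $\cF_n$ is a direct summand of $\cF_n'$. By the K\"unneth formula, the direct image with compact supports of $\cL_\psi(\varphi)$ on $\Conf_n$ is
\[\cF_n'\otimes(\Lambda^nV)^{\otimes k}[-kn].\]
The sign character $\Lambda^nV$ appears because $S_n$ permutes $n$ complexes concentrated in degree $k$. It does not affect the sum over $r$, since $\Lambda^nV\otimes\Lambda^rV\cong\Lambda^{n-r}V$. Lemma \ref{lem:betti} therefore gives
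\[B_n\leq3\cdot4^{(7k+20)n}\leq3\cdot2^{14(k+3)n}\leq3q^{n/64},\]
where the last step uses $14\cdot64\leq900$. Now apply Proposition \ref{prop:sieve} with $w=1$, using Lemma \ref{lem:kltriple}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:signs}]
Put $y=2\cos\theta_P$. By Theorem \ref{thm:kloosterman} for $k=1,2$, the averages of $y$ and $y^2$ over primes of degree $n$ tend to $0$ and $1$. On $[-2,2]$ we have
\[y^2+2y\leq8\cdot\mathbf 1_{y>0},\qquad y^2-2y\leq8\cdot\mathbf 1_{y<0}.\]
Averaging gives the first claim.

For the second, let $N=\lfloor(\log_2q)/900\rfloor-3$, which is at least a positive absolute constant times $\log q$. The functions $\sin((k+1)\theta)/\sin\theta$ with $0\leq k\leq N$ are orthonormal for $\mu_{ST}$, and they span the even trigonometric polynomials of degree at most $N$. By Theorem \ref{thm:kloosterman}, the average of any such polynomial over the angles $\theta_P$ tends to its integral against $\mu_{ST}$. The indicator function of $I$ on $[0,\pi]$ lies between two such polynomials whose difference has integral $O(1/N)$. They are obtained by symmetrizing Selberg's majorant and minorant \cite[Chapter 1]{Montgomery}. The claim follows.
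\end{proof}

\end{document}
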